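\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\oT}{\overline{\mathbf{T}}}
\newcommand{\oV}{\overline{V}}
\newcommand{\oG}{\overline{G}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
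\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Heegner point main conjecture at $2$]{Twisted Heegner points and Perrin-Riou's main conjecture at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Perrin-Riou's Heegner point main conjecture at $p=2$, as an equality of integral ideals, for every elliptic curve $E/\Q$ with good ordinary reduction at $2$ and every imaginary quadratic field $K$ satisfying the Heegner hypothesis. Nothing is assumed about $E[2]$, the decomposition of $2$ in $K$, or the analytic rank. With an explicit correction factor, the result extends to the twists by all ring class characters of $2$-power order unramified at the bad primes of $E$. The proof shows, for any good ordinary prime $p$, that the main conjectures for all twists of $p$-power order are equivalent. For $p=2$ this reduces the conjecture to the Birch--Swinnerton-Dyer formula for one quadratic twist of rank one, which is supplied by recent work of Smith and of OpenAI.
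\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider an elliptic curve $E/\Q$ of conductor $N$, with newform $f=\sum a_nq^n$, and an imaginary quadratic field $K$ of discriminant $D$. We place a single condition on $K$.

\begin{assu}[Heegner hypothesis]\label{assu:heeg}
Every prime factor of $N$ splits in $K$.
\end{assu}

Fix a prime $p$ of good ordinary reduction for $E$. We allow $p=2$, and $p$ may be split, inert or ramified in $K$. Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension, with Galois group $\Gamma$.

Let $\chi$ be a ring class character of $K$ of $p$-power order and of conductor prime to $N$; the classical case is $\chi=1$. Choose a ring $\cO=\Z_p[\mu_{p^a}]$ containing its values, put $\Lambda=\cO[[\Gamma]]$, and let $\iota$ be the involution of $\Lambda$ which inverts $\Gamma$ and $\mu_{p^a}$. With $T$ the $p$-adic Tate module of $E$, set
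\[
\bT=T\otimes_{\Z_p}\Lambda(\Psi),\qquad \Psi(g)=\chi(g)[g]^{-1},\qquad \bA=\Hom(\bT,\mu_{p^\infty}).
\]
We write $S_\chi$ for the Greenberg Selmer group of $\bT$, and $X_\chi$ for the Pontryagin dual of that of $\bA$ (see Section~\ref{sec:sel}).

By a \emph{parametrization} we mean a nonconstant morphism $\pi:X_1(N)\to E$ over $\Q$ which sends the cusps to torsion points. The usual parametrizations by $X_0(N)$ are examples. The Manin constant is defined by $\pi^*\omega_E=c_\pi\omega_f$, where $\omega_E$ is a N\'eron differential. The images under $\pi$ of Heegner points give a class $\kappa_\chi\in S_\chi$ (see Section~\ref{sec:heeg}). Call $\ell\nmid Np$ a \emph{Kolyvagin prime} if it is inert in $K$ and $p$ divides both $\ell+1$ and $a_\ell$. Put
\[
t_\chi=\prod_\ell(\zeta_\ell-1),
\]
where $\ell$ runs over the Kolyvagin primes at which $\chi$ ramifies and $\zeta_\ell$ generates the image under $\chi$ of the inertia group at $\ell$.

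For $\chi=1$ we have $t_\chi=1$, and the following is the main conjecture of Perrin-Riou \cite[Conj.~B]{PR} and Howard \cite{How}. It is the case $N^-=1$ of \cite[Conj.~1.2]{BCK18}, with the Manin constant restored and with no restriction on $p$.\footnote{A factor $\#\cO_K^\times/2$ is often included. It is a $p$-adic unit unless $(p,D)=(2,-4)$ or $(3,-3)$, and with our normalization of $\kappa_\chi$ it does not occur in these cases either.}

\begin{conj}[Heegner point main conjecture]\label{conj}
The module $S_\chi$ has $\Lambda$-rank one, and there is a torsion $\Lambda$-module $M_\chi$ such that:
\begin{enumerate}
\item $\ch(M_\chi)=\ch(M_\chi)^\iota$;
\item $X_\chi\sim\Lambda\oplus M_\chi\oplus M_\chi$;
\item $\ch(S_\chi/\Lambda\kappa_\chi)=c_\pi t_\chi\cdot\ch(M_\chi)$.
\end{enumerate}
\end{conj}

\subsection{Main results}

\begin{thm}[Main result]\label{thm:main}
Let $E/\Q$ be any elliptic curve with good ordinary reduction at $2$, and let $K$ satisfy Assumption~\ref{assu:heeg}. Then Conjecture~\ref{conj} holds for $p=2$, for every parametrization $\pi$ and every ring class character $\chi$ of $2$-power order and conductor prime to $N$.
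\end{thm}

In particular, $E$ may have rational $2$-torsion or complex multiplication, and its Tamagawa numbers may be even. We deduce the theorem from a result which holds for all $p$. Write $E^d$ for the quadratic twist by $d$, and $\Sha_{\mathrm{an}}$ for the order of the Tate--Shafarevich group predicted by the Birch--Swinnerton-Dyer formula.

\begin{thm}\label{thm:allp}
Let $p$ be any good ordinary prime for $E$, and let $K$ satisfy Assumption~\ref{assu:heeg}.
\begin{enumerate}
\item For every $\chi$, the module $S_\chi$ is torsion-free of rank one, parts (1) and (2) of Conjecture~\ref{conj} hold, and $\mu(M_\chi)=0$.
\item There is a distinguished polynomial $P_\chi$ such that
\[
\ch(S_\chi/\Lambda\kappa_\chi)=c_\pi t_\chi P_\chi\cdot\ch(M_\chi).
\]
The degree of $P_\chi$ does not depend on $\chi$.
\item Let $d=1$ or, if $p=2$, let $d\equiv1\pmod 4$ be any square-free integer prime to $ND$. Let $\chi$ be the character of $K(\sqrt d)/K$. If $\ord_{s=1}L(E^d/K,s)=1$, then
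\[
2\ord_pP_\chi(0)=\ord_p\bigl(\Sha_{\mathrm{an}}(E^d/K)/\#\Sha(E^d/K)\bigr),
\]
where $P_\chi(0)$ is the value at the trivial character of $\Gamma$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:odd}
Let $p$ be an odd good ordinary prime, and let $K$ satisfy Assumption~\ref{assu:heeg}. Then Conjecture~\ref{conj} holds for every $\chi$ in each of the following cases:
\begin{enumerate}
\item $\ord_{s=1}L(E/K,s)=1$;
\item $p>3$ splits in $K$, the $G_\Q$-module $E[p]$ is irreducible, and $D\neq-3$ is odd.
\end{enumerate}
\end{cor}

Under Assumption~\ref{assu:heeg}, case (1) contains the main theorem of \cite{BCK18}, freed from its hypotheses on the ramification and image of $E[p]$ and on the splitting of $p$.

\begin{rem}
The proof of Theorem~\ref{thm:allp} quotes only published results. The passage to Theorem~\ref{thm:main} uses the main theorems of the preprints \cite{Smi} and \cite{OAI1}, and Corollary~\ref{cor:odd}(1) uses that of the preprint \cite{OAI2}. These results are stated in Section~\ref{sec:proof} and are used nowhere else.
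\end{rem}

\subsection{Outline of the proof}

Bertolini \cite{Ber} and Howard \cite{How} obtained upper bounds for $X_1$ by Kolyvagin's method. Cases of the equality were then proved by Wan \cite{Wan} using Eisenstein congruences, and by Burungale--Castella--Kim \cite{BCK18,BCK21} using W.~Zhang's work on Kolyvagin's conjecture. The hypotheses have since been varied and weakened in \cite{Swe,BLV}, and in \cite{CGLS,CGS} when $E[p]$ is reducible. Burungale--Castella--Skinner \cite{BCS} treat case (2) of Corollary~\ref{cor:odd} for $\chi=1$, up to powers of $p$ in general and integrally when the image is $\GL_2(\F_p)$. An equivariant form of the conjecture over ring class fields is studied by Castella--Sano \cite{CS}. As far as we know, $p$ is odd in all of this work. The closest work at $p=2$ is \cite{OAI1}, which on the way to the Birch--Swinnerton-Dyer formula compares a Selmer determinant with measures attached to CM points, over auxiliary fields in which $2$ splits.

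We measure the failure of Conjecture~\ref{conj} by a fractional ideal, the \emph{defect}, defined through the determinant of a Selmer complex. There are four steps.

In Section~\ref{sec:indiv} we prove that $\kappa_\chi/t_\chi$ is indivisible, even after localization at any Kolyvagin prime where $\chi$ is unramified. This follows the method of Cornut and Vatsal \cite{Cor,Vat03,CV07}. Working on $X_1(N)$, as in \cite{Vat05}, removes all conditions on $E[p]$. We then bound the Selmer group over the field $\F_p((\gamma-1))$, where $\gamma$ generates $\Gamma$. Complex conjugation acts nontrivially on this field, so Galois descent can replace the eigenspace decomposition that is missing at $p=2$.

In Section~\ref{sec:equiv} we show that the reduction of the defect is independent of $\chi$. At split primes this is a comparison of Euler factors in the manner of Greenberg--Vatsal \cite{GV} and Kriz--Li \cite{KL}. At a Kolyvagin prime the Euler factor vanishes modulo $p$, so that comparison gives nothing. We use instead that $\kappa_\chi/t_\chi$ reduces to a combination of Kolyvagin's derived classes. These primes matter: the quadratic twists that avoid them have density zero. For quadratic characters, the divisibility of twisted Heegner points by powers of $2$ and their relation with derived classes also appear in \cite{Tia} and \cite{Sun}.

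In Section~\ref{sec:div} we prove Howard's divisibility away from $p\Lambda$. The argument is the reduction to a core vertex of Mazur--Rubin \cite{MR} and Howard, carried out with sequences of primes as in Sweeting's work \cite{Swe}. Limits of finite free complexes, and changes of local condition that preserve determinants, are also basic tools in \cite{OAI1}.

In Section~\ref{sec:values} we evaluate the defect at the trivial character by the Gross--Zagier formula. As in \cite{BCK18}, a divisibility together with an equality of values gives the main conjecture. When $p=2$, the second step lets us test the value on any quadratic twist, and this removes the hypothesis on the rank.

\begin{rem}
We do not treat the generalized Heegner hypothesis ($N^-\neq1$), for which our argument would need, among other things, an analogue of Theorem~\ref{thm:ihara} for Shimura curves. For odd $p$ we do not prove that $P_\chi=1$ beyond Corollary~\ref{cor:odd}.
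\end{rem}

\section{Selmer structures}\label{sec:sel}

Let $\varpi$ be a uniformizer of $\cO$, let $\Omega=\Lambda/\varpi=\F_p[[\Gamma]]$, and let $k$ be the fraction field of $\Omega$. The module $\oT=\bT/\varpi$ does not depend on $\chi$. We fix a complex conjugation $\tau$ and extend the action on $\bT$ to $G_\Q$ by letting $\tau$ act as $\tau\otimes\iota$. The Weil pairing $e$ is extended bilinearly, so that $e(x,(1\otimes\iota)y)$ is a perfect $G_K$-equivariant sesquilinear pairing $\bT\times\bT\to\Lambda(1)$. Tensor products of complexes are derived. All our constructions commute with enlarging $\cO$.

Let $K[c]$ be the ring class field of conductor $c$, and let $m$ be the prime-to-$p$ part of the conductor of $\chi$. Since $\chi$ has $p$-power order, $m$ is square-free and prime to $D$, and a prime $\ell\mid m$ is congruent modulo $p$ to $1$ if it splits and to $-1$ if it is inert. Recall that an inert prime $\ell\nmid c$ splits completely in $K[c]/K$, that a split place $v\nmid p$ has nontrivial Frobenius $\gamma_v\in\Gamma$, and that the places above $p$ are totally ramified in $K[cp^\infty]/K[cp]$.

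For $v\mid p$ let $0\to T^+\to T\to T^-\to0$ be the ordinary filtration, and define $\bT^\pm$ accordingly. The module $T^-$ is unramified and $\Fr_p$ acts on it by the unit root $\alpha$ of $x^2-a_px+p$, which is not a root of unity. We shall use three kinds of Galois elements.
\begin{enumerate}
\item[(G1)] There is $g\in G_K$ with $\Psi(g)=1$ which acts on $T$ by a scalar $u\neq1$. Indeed, by Serre's open image theorem or the theory of complex multiplication some $g_0\in G_K$ acts by a scalar of infinite order, and we take $g=g_0\tau g_0\tau^{-1}$.
\item[(G2)] The elements of $G_K$ acting trivially on $E[p]$ act on $\oT$ through an open subgroup $\Gamma'\subset\Gamma$. The same holds for $G_{K_v}$ if $v$ is split or divides $p$.
\item[(G3)] For $v\mid p$ there is $g\in G_{K_v}$ with $\Psi(g)=1$ which acts on $T^-$ by a positive power of $\alpha$.
\end{enumerate}

\subsection{Selmer complexes}

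Let $\Sigma$ be the set of places of $K$ dividing $Npm$, and $G_\Sigma$ the Galois group of the maximal extension unramified outside $\Sigma$. With $\bA^-=\Hom(\bT^+,\mu_{p^\infty})$, put
\begin{align*}
S_\chi&=\ker\Bigl(\rH^1(G_\Sigma,\bT)\to\bigoplus_{v\mid p}\rH^1(K_v,\bT^-)\Bigr),\\
X_\chi&=\ker\Bigl(\rH^1(G_\Sigma,\bA)\to\bigoplus_{v\mid p}\rH^1(K_v,\bA^-)\oplus\bigoplus_{v\mid Nm}\rH^1(K_v,\bA)\Bigr)^\vee.
\end{align*}
We use the Selmer complexes of \cite[Ch.~6]{Nek}; since $K$ is totally imaginary, that theory applies for $p=2$. Let $C_\chi$ be the Selmer complex of $\bT$ with the local conditions
\[
U_v=\RG(K_v,\bT^+)\quad(v\mid p),\qquad U_v=\tau_{\leq1}\RG(K_v,\bT)\quad(v\mid Nm).
\]
It is a perfect complex, and there is an exact triangle
\begin{equation}\label{eq:triangle}
C_\chi\longrightarrow\RG(G_\Sigma,\bT)\longrightarrow\bigoplus_{v\mid p}\RG(K_v,\bT^-)\oplus\bigoplus_{v\mid Nm}\rH^2(K_v,\bT)[-2].
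\end{equation}
For a quotient $R$ of $\Lambda$, the complex $C_\chi\otimes R$ is the Selmer complex of $\bT\otimes R$ with the conditions $U_v\otimes R$. Adding to $\Sigma$ a place with the unramified condition changes nothing.

\begin{lem}\label{lem:local}
Let $v\nmid p$ be a finite place of $K$.
\begin{enumerate}
\item If $v$ is split, then $\tau_{\leq1}\RG(K_v,\bT)$ is the unramified condition $[\bT^{I_v}\xrightarrow{\Fr_v-1}\bT^{I_v}]$, and $\RG(K_v,\bT)\otimes k=0$.
\item If $v=\ell$ is an inert divisor of $m$ which is not a Kolyvagin prime, then $\RG(K_v,\bT)=0$.
\item If $v=\ell$ is a Kolyvagin prime dividing $m$, then $\rH^1(K_v,\bT)$ and $\rH^2(K_v,\bT)$ are isomorphic to $(\Lambda/(\zeta_\ell-1))^2$. The map $U_v\otimes\Omega\to\RG(K_v,\oT)$ is bijective on $\rH^0$, and it identifies $\rH^1(U_v\otimes\Omega)$ with a complement of the unramified classes.
\end{enumerate}
\end{lem}

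\begin{proof}
(1) We have $\rH^1(I_v,\bT)=\rH^1(I_v,T(\chi))\otimes_\cO\Lambda$. Because $\gamma_v\neq1$, neither this module nor $\bT^{I_v}$ has a nonzero vector fixed by Frobenius. This gives the first claim. The second follows from (G2), local duality and the Euler characteristic formula.

In (2) and (3) we have $\RG(K_\ell,\bT)=\RG(K_\ell,T(\chi))\otimes_\cO\Lambda$. Since $\chi$ is trivial on $\Q_\ell^\times$, there is a Frobenius element of $G_{K_\ell}$ in the kernel of $\chi$. It acts on $T$ by $\Fr_\ell^2=a_\ell\Fr_\ell-\ell\equiv a_\ell\Fr_\ell+1\pmod p$. If $p\nmid a_\ell$, then $\rH^0(K_\ell,E[p])=0$ and all the local cohomology vanishes. If $p\mid a_\ell$, then
\[
\rH^1(K_\ell,T(\chi))=\rH^0(K_\ell,T(\chi)\otimes\Q_p/\Z_p)=(\zeta_\ell-1)^{-1}T(\chi)/T(\chi),
\]
and $\rH^2$ is found by duality. The cocycle attached to $t/(\zeta_\ell-1)$ takes the value $t$ on an inertia element $\sigma$ with $\chi(\sigma)=\zeta_\ell$. Hence $\rH^1(K_\ell,T(\chi))/\varpi$ maps isomorphically to $\Hom(I_\ell,E[p])$. The claim on $\rH^0$ holds because the cone $\rH^2(K_v,\bT)[-2]\otimes\Omega$ lies in degrees $1$ and $2$.
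\end{proof}

By (G1)--(G3), the groups $\rH^0(K,\bA)$ and $\rH^0(K_v,\bA^-)$ are finite, while $\rH^0(K_v,\bT^-)=0$ and $\rH^0(K,\bT/\fP)=0$ for every height one prime $\fP$. Thus $S_\chi$ is torsion-free, and Poitou--Tate duality gives
\begin{equation}\label{eq:coh}
\rH^0(C_\chi)=0,\qquad\rH^1(C_\chi)=S_\chi,\qquad\rH^2(C_\chi)\sim X_\chi,\qquad\#\rH^3(C_\chi)<\infty.
\end{equation}

The local conditions are isotropic. At $v\mid p$ the cup product vanishes on cochains. At $v\nmid p$ the complex $U_v$ is represented by free modules in degrees $0$ and $1$. For such a complex, isotropy only means that the pairing vanishes on $\rH^1(U_v)$, and no homotopy has to be chosen; here it holds because $\rH^1(U_v)$ is torsion. So \cite[\S6.3]{Nek} provides a sesquilinear cup product
\[
\langle\ ,\ \rangle:\rH^2(C_\chi)\times\rH^1(C_\chi)\longrightarrow\Lambda,
\]
compatible with base change. By local duality, each $U_v$ is its own orthogonal complement after localizing at a height one prime $\fP$. Hence the cup product induces an isomorphism
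\begin{equation}\label{eq:dual}
(C_\chi)_\fP\simeq\mathrm{RHom}_\Lambda(C_\chi^\iota,\Lambda)_\fP[-3].
\end{equation}

\subsection{The defect}

Let $R$ be one of $\Lambda$, $\Omega$, $\Z_p$, with fraction field $Q$. Let $C$ be a perfect complex over $R$ with a cup product as above, and let $z\in\rH^1(C\otimes Q)$. We say that $(C,z)$ is \emph{of rank one} if $C\otimes Q$ has cohomology only in degrees $1$ and $2$, the class $z$ is a basis of $\rH^1$, and $\langle\,\cdot\,,z\rangle$ is an isomorphism $\rH^2\to Q$. These data trivialize $\det(C\otimes Q)$, and so turn $\det(C)$ into a fractional ideal $\sL(C,z)$, the \emph{defect}. We normalize it so that at a height one prime $\fP$
\begin{equation}\label{eq:defect}
\ord_\fP\sL(C,z)=\mathrm{ind}_\fP(z)+\ord_\fP\langle\rH^2(C),z\rangle+\sum_i(-1)^{i+1}\length\rH^i(C)_{\fP,\tors},
\end{equation}
where $\mathrm{ind}_\fP(z)$ is the valuation of $z$ relative to the lattice $\rH^1(C)_\fP/\tors$. The defect has the following properties.
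\begin{enumerate}
\item[(D1)] $\sL(C,az)=aa^\iota\sL(C,z)$ for $a\in Q^\times$.
\item[(D2)] If $C'\to C$ respects the cup products and its cone $Z$ has torsion cohomology, then $\sL(C,z)=\sL(C',z)\prod_i\ch(\rH^i(Z))^{(-1)^{i+1}}$.
\item[(D3)] Let $R=\Lambda$ and $z\in\rH^1(C)$. Let $\fP$ be $(\varpi)$ or, when $\cO=\Z_p$, the augmentation ideal. If $(C\otimes\Lambda/\fP,z)$ is of rank one, then so is $(C,z)$. Moreover $\rH^2(C)_\fP$ is free, $\sL(C,z)$ is prime to $\fP$, and its reduction is $\sL(C\otimes\Lambda/\fP,z)$.
\end{enumerate}
Property (D2) is the multiplicativity of determinants. For (D3), a minimal model of $C_\fP$ is $[\Lambda_\fP\to\Lambda_\fP]$, and its first term is generated by the cocycle $z$. So the differential vanishes, and $\langle\,\cdot\,,z\rangle$ is an isomorphism on the second term. The rest is base change for determinants.

By \eqref{eq:coh} and \eqref{eq:dual}, if $z\in S_\chi$ and $(C_\chi,z)$ is of rank one, then
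\begin{equation}\label{eq:char}
\sL(C_\chi,z)=\ch(S_\chi/\Lambda z)\cdot\ch(S_\chi/\Lambda z)^\iota\cdot\ch(X_{\chi,\tors})^{-1}.
\end{equation}

\subsection{Changing one local condition}\label{ss:switch}

Let $R$ be a quotient of $\Lambda/p^j$ by an $\iota$-stable ideal. Let $\ell\nmid Np$ be an inert prime with $p^j\mid\ell+1$ such that $G_{K_\ell}$ acts trivially on $\bT\otimes R$. Then $\cH=\rH^1(K_\ell,\bT\otimes R)$ is free of rank four and carries a perfect pairing. A direct summand $\cF\subset\cH$ defines a local condition, namely the fibre of $\tau_{\leq1}\RG(K_\ell,\bT\otimes R)\to(\cH/\cF)[-1]$. The unramified classes give the unramified condition.

Suppose that $\cH=\cF\oplus\cF'$, with both summands isotropic of rank two. Let $C$, $C'$ and $C^\sharp$ be Selmer complexes with the conditions $\cF$, $\cF'$ and $\cH$ at $\ell$, and with the same isotropic conditions elsewhere. There are exact triangles
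\begin{equation}\label{eq:switch}
C\to C^\sharp\xrightarrow{\loc}(\cH/\cF)[-1],\qquad C'\to C^\sharp\xrightarrow{\loc}(\cH/\cF')[-1].
\end{equation}
By the definition of the cup product, their connecting maps satisfy
\begin{equation}\label{eq:adj}
\langle\partial x,z\rangle=\pm\langle x,\loc z\rangle,\qquad\langle\partial'x,w\rangle=\pm\langle x,\loc w\rangle
\end{equation}
for $x\in\cH$, $z\in\rH^1(C)$ and $w\in\rH^1(C')$. The next lemma uses only these formal properties.

\begin{lem}\label{lem:switch}
Let $R$ be $\Lambda$ or $\Omega$. Suppose given $\cH=\cF\oplus\cF'$ as above, triangles \eqref{eq:switch} of perfect complexes, and classes $z\in\rH^1(C\otimes Q)$, $w\in\rH^1(C'\otimes Q)$ satisfying \eqref{eq:adj}. Assume that $(C,z)$ is of rank one, that $\loc z\neq0$, and that some $R$-linear isomorphism $\cF\to\cF'$ carries $\loc z$ to $\loc w$. Then $(C',w)$ is of rank one and $\sL(C',w)=\sL(C,z)$.
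\end{lem}

\begin{proof}
Work first over $Q$. By \eqref{eq:adj} the map $\partial$ is nonzero. Hence $C^\sharp$ has cohomology only in degree one, of dimension two. As $w$ has nonzero image in $\cH/\cF$, the classes $z,w$ are a basis of it. The second triangle now shows that $\rH^1(C')=Qw$ and that $\rH^2(C')$ is a line. On this line $\langle\,\cdot\,,w\rangle$ is nonzero by \eqref{eq:adj}. So $(C',w)$ is of rank one.

The basis $z,w$ turns $\det(C^\sharp)$ into a fractional ideal $\sL^\sharp$. Let $\mathfrak c$ be the content of $\loc z$, that is, the greatest common divisor of its coordinates. It is also the content of $\loc w$. Locally at a height one prime, $\cH/\cF$ has a basis $e_1,e_2$ such that $\loc w$ generates $\mathfrak c\,e_1$. The form $\langle\,\cdot\,,\loc z\rangle$ kills $e_1$, because $\partial(\loc w)=0$, and so it sends $e_2$ to a generator of $\mathfrak c^\iota$. Taking determinants in the first triangle gives $\sL(C,z)=\sL^\sharp\,\mathfrak c^\iota\,\mathfrak c^{-1}$. The second triangle gives the same expression for $\sL(C',w)$.
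\end{proof}

\section{Heegner point Kolyvagin systems}\label{sec:heeg}

We use the model of $X_1(N)$ which classifies elliptic curves with a point of order $N$. Since $\pi^*\omega_E$ is a multiple of $\omega_f$, the maps $\pi\circ\langle a\rangle-\pi$ and $\pi\circ T_\ell-a_\ell\pi$ (for $\ell\nmid N$) are constant, with values in $E(\Q)_\tors$.

Fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\simeq\Z/N\Z$ and a generator of $\mathfrak N^{-1}/\cO_K$. For $c$ prime to $N$, this generator lifts uniquely to a point of order $N$ on $\mathbf C/(\Z+c\cO_K)$, which defines a point $x_c\in X_1(N)$. For $c>1$ it is defined over an abelian extension of $K$ whose Galois group over $K[c]$ is $(\Z/N\Z)^\times/\{\pm1\}$, acting by diamond operators. The points $\pi(x_c)$ therefore satisfy the usual norm relations \cite{PR} modulo $E(\Q)_\tors$. If $\ell\nmid Nc$ is inert, the $\ell$-isogeny $x_{c\ell}\to x_c$ reduces to the Frobenius isogeny of a supersingular curve. Hence $x_c\equiv\Fr_\ell(x_{c\ell})$ modulo every prime above $\ell$.

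For $n$ square-free and prime to $NDp$, put $\cG_n=\Gal(K[np^\infty]/K)$ and $G_n=\Gal(K[np^\infty]/K[p^\infty])$. Then $G_n=\prod_{\ell\mid n}G_\ell$, where $G_\ell$ is cyclic of order $\ell-1$ or $\ell+1$. Fix a generator $\sigma_\ell$ of $G_\ell$, use the same name for a lift to an inertia group at $\ell$, and take $\zeta_\ell=\chi(\sigma_\ell)$. Let $N_\ell$ be the norm element of $G_\ell$.

For $s\geq1$ the points
\[
y'_{n,s}=\alpha^{-s}\bigl(\pi(x_{np^s})-\alpha^{-1}\pi(x_{np^{s-1}})\bigr)
\]
are norm-compatible in $s$ and fixed by the diamond operators, both modulo $E(\Q)[p^\infty]$. The trace from level $s+t$ to level $s$ is multiplication by $p^t$ on this finite group. So the trace $y_{n,s}$ of $y'_{n,s+t}$ is independent of $t\gg0$, lies in $E(K[np^s])\otimes\Z_p$, and is congruent to $y'_{n,s}$ modulo $E(\Q)[p^\infty]$. For the same reason the norm-compatible sequences $y_n=(y_{n,s})_s$ satisfy exactly
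\begin{equation}\label{eq:norm}
N_\ell\,y_{n\ell}=\cE_\ell\,y_n,\qquad
\cE_\ell=\begin{cases}a_\ell&\text{if $\ell$ is inert,}\\ a_\ell-\Fr_v-\Fr_v^{-1}&\text{if $\ell=v\bar v$ splits.}\end{cases}
\end{equation}
For $\ell$ inert the points $y_{n\ell,s}$ reduce to points over $\F_{\ell^2}$, so $y_{n\ell}\equiv\Fr_\ell(y_n)$ modulo every prime above $\ell$.

Write $\mathbb H_n(W)=\varprojlim_s\rH^1(K[np^s],W)$, and regard $y_n$ as an element of $\mathbb H_n(T)$ by the Kummer map. Shapiro's lemma and the homomorphism $\cO[[\cG_m]]\to\Lambda$ given by $g\mapsto\chi(g)^{-1}[g]$ define a map $\mathbb H_m(T)\to\rH^1(K,\bT)$. We let $\kappa_\chi$ be the image of $y_m$. On $X_0(N)$, complex conjugation acts on the points $x_c$ as the Fricke involution composed with the Artin symbol of $\mathfrak N^{\pm1}$. Hence
\begin{equation}\label{eq:tau}
\tau\kappa_\chi\in\Lambda^\times\kappa_\chi.
\end{equation}

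If $W$ is finite, the norm maps between the groups $\rH^0(K[np^s],W)$ are eventually multiplication by $p$, so these groups form a pro-zero system. By inflation-restriction,
\begin{equation}\label{eq:res}
\mathbb H_n(W)\xrightarrow{\ \sim\ }\mathbb H_{nn'}(W)^{G_{n'}},
\end{equation}
and the same holds for the semi-local cohomology at $p$. This is why rational torsion causes no difficulty below.

Let $n$ be a product of distinct inert primes $\ell\nmid Npm$ with $p^j$ dividing $\ell+1$ and $a_\ell$. Put $D_\ell=\sum_{i=1}^{\ell}i\sigma_\ell^i$ and $D_n=\prod_{\ell\mid n}D_\ell$. As $(\sigma_\ell-1)D_\ell=\ell+1-N_\ell$, the class of $D_ny_{mn}$ in $\mathbb H_{mn}(E[p^j])$ is fixed by $G_n$. It descends by \eqref{eq:res}, and we let $\kappa_{\chi,n}\in\rH^1(K,\bT/p^j)$ be the image of the descended class. For $\chi=1$ and $j=1$ we write $\bar\kappa_n\in\rH^1(K,\oT)$.

A class at $\ell$ is \emph{transverse} if it is inflated from $G_\ell$, viewed as the Galois group of the completion of $K[\ell p]$ over $K_\ell$. The transverse classes form a complement of the unramified ones. They are isotropic if $p^{j+1}\mid\ell+1$. Indeed, a character $G_\ell\to\Z/p^j$ then lifts to $\Z/p^{j+1}$, and the cup square of the lift is killed by $2$ in $\rH^2(K_\ell,\Z/p^{j+1})\simeq\Z/p^{j+1}$.

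\begin{lem}\label{lem:koly}
The class $\kappa_{\chi,n}$ is unramified outside $Npmn$ and has trivial image in $\rH^1(K_v,\bT^-/p^j)$ for $v\mid p$. Likewise $\kappa_\chi\in S_\chi$. For $\ell\mid n$ we have
\begin{equation}\label{eq:fs}
\kappa_{\chi,n}(\sigma_\ell)=(\Fr_\ell\otimes1)\,\kappa_{\chi,n/\ell}(\Fr_\ell^2),
\end{equation}
and $\kappa_{\chi,n}$ is transverse at $\ell$ if $p^{j+1}\mid\ell+1$.
\end{lem}

\begin{proof}
The assertion on ramification is clear. At a place above $p$, the image of a Kummer class in the cohomology of $T^-$ depends only on the reduction of the point. A norm-compatible sequence in a totally ramified $p$-tower has trivial reduction. The assertions at $p$ follow from this and the semi-local form of \eqref{eq:res}.

The rest is Kolyvagin's computation (cf.\ \cite{McC}). We may restrict to the fields $K[mnp^s/\ell]$, in which $\ell$ splits completely. Let $P$ and $P'$ be the conjugates of $D_{n/\ell}y_{mn/\ell,s}$ and $D_{n/\ell}y_{mn,s}$ by one element of $\cG_{mn}$. Put $a=a_\ell/p^j$, $b=(\ell+1)/p^j$ and $B=bP'-aP$. Then $(\sigma_\ell-1)D_\ell P'=p^jB$ and $N_\ell B=0$, so $\sigma_\ell\mapsto B$ extends to a cocycle $g\mapsto B_g$ of $G_\ell$. The cocycle
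\[
g\longmapsto(g-1)(p^{-j}D_\ell P')-B_g
\]
takes values in $E[p^j]$ and restricts to the Kummer class of $D_\ell P'$. Its class is compatible with corestriction in $s$, so by \eqref{eq:res} it is the descended class. Its value at $\sigma_\ell$ reduces to $-\widetilde B=(a-b\Fr_\ell)\widetilde P$, where the tilde denotes reduction. The Kummer class of $P$ takes at $\Fr_\ell^2$ the value $(\Fr_\ell^2-1)p^{-j}\widetilde P=(a\Fr_\ell-b)\widetilde P$. Since $\Fr_\ell^2$ fixes $\widetilde P$, this proves \eqref{eq:fs}. Finally, $D_\ell P'$ reduces to $\frac12\ell(\ell+1)\widetilde P'$, so it is locally divisible by $p^j$ when $p^{j+1}\mid\ell+1$.
\end{proof}

Let $m_0$ be the product of the Kolyvagin primes dividing $m$. For $n\mid m_0$ let $b_n\in\F_p$ be the reduction of $\prod_{\ell\mid n}a_\ell/(\zeta_\ell-1)\in\cO$. For $\ell\mid m/m_0$, the image of $\cE_\ell$ in $\Omega$ is nonzero.

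\begin{lem}\label{lem:z}
There is a unique $z_\chi\in S_\chi$ with $\kappa_\chi=t_\chi z_\chi$. Its image in $\rH^1(K,\oT)$ is
\begin{equation}\label{eq:zbar}
\bar z_\chi=\prod_{\ell\mid m/m_0}\cE_\ell\cdot\sum_{n\mid m_0}b_{m_0/n}\,\bar\kappa_n.
\end{equation}
\end{lem}

\begin{proof}
Put $\epsilon_\ell=\sum_{\sigma\in G_\ell}\chi(\sigma)\sigma$ and $\epsilon=\prod_{\ell\mid m}\epsilon_\ell$. The map $\cO[[\cG_m]]\to\Lambda$ factors through the largest quotient $R_\chi$ on which $G_m$ acts by $\chi^{-1}$. Multiplication by $\epsilon$ identifies $R_\chi$ with the $\chi^{-1}$-eigenspace of $G_m$ in $\cO[[\cG_m]]$. As in \eqref{eq:res}, all the relevant groups $\rH^0$ vanish. So $\mathbb H_m(T)\otimes\cO$ is $\cO$-torsion-free, and $\epsilon$ identifies $\rH^1(K,T\otimes R_\chi)$ with its $\chi^{-1}$-eigenspace. The image of $y_m$ corresponds to $\epsilon y_m$. Modulo $\varpi$ we have $R_\chi/\varpi=\F_p[[\cG_1]]$, and $\epsilon$ induces the restriction map \eqref{eq:res}.

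For $\ell\mid m_0$ we have $\epsilon_\ell=N_\ell+(\zeta_\ell-1)D_\ell'$, where
\[
D'_\ell=\sum_{i=1}^\ell\frac{\zeta_\ell^i-1}{\zeta_\ell-1}\,\sigma_\ell^i\equiv D_\ell\pmod\varpi.
\]
Expanding the product and using \eqref{eq:norm}, we get
\[
\epsilon y_m=t_\chi\prod_{\ell\mid m/m_0}\epsilon_\ell\cdot\sum_{n\mid m_0}\Bigl(\prod_{\ell\mid m_0/n}\frac{a_\ell}{\zeta_\ell-1}\Bigr)D'_n\,y_{nm/m_0}.
\]
The cofactor of $t_\chi$ lies in the same eigenspace and defines $z_\chi$. This class lies in $S_\chi$ because $\rH^1(K_v,\bT^-)$ has no $\varpi$-torsion, by (G2). Formula \eqref{eq:zbar} follows from $\epsilon_\ell\equiv N_\ell\pmod\varpi$ and \eqref{eq:norm}.
\end{proof}

\section{Indivisibility of Heegner points}\label{sec:indiv}

From here to the end of Section~\ref{sec:div} we assume that $\pi$ is \emph{optimal}, meaning that $J_1(N)\to E$ has connected kernel. We use two results on the supersingular points of the modular curves $X(M)$ of full level $M$ in characteristic $q\nmid M$.

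\begin{thm}[Ihara \cite{Iha}]\label{thm:ihara}
Let $M\geq3$, and let $Y$ be a connected component of $X(M)_{\overline\F_q}$. Give $Y$ the $\F_{q^2}$-structure obtained by twisting the $q^2$-Frobenius by the scalar $-q$, so that all supersingular points are rational. Then $Y$ has no nontrivial connected finite \'etale cover in which all supersingular points split completely. Consequently, by class field theory, their differences generate $\mathrm{Jac}(Y)(\F_{q^2})$.
\end{thm}

An element of $\Gal(K^{\mathrm{ab}}/K)$ is called \emph{$p$-rational} if it is the Artin symbol of a finite id\`ele whose component at $p$ lies in $K^\times\Q_p^\times$.

\begin{thm}[Cornut--Vatsal {\cite[Cor.~2.10 and \S3]{CV05}}]\label{thm:cv}
Let $q\nmid Mp$ be inert in $K$. Let $h_1,h_2,\dots$ be distinct points of $X(M)$ with complex multiplication by $K$ which come from a single $\GL_2(\Q_p)$-orbit. Let $\mathfrak R\subset\Gal(K^{\mathrm{ab}}/K)$ be a finite set whose elements are distinct modulo the $p$-rational elements. Then for all large $s$ the following holds. Every family $(u_\rho)_{\rho\in\mathfrak R}$ of supersingular points, with $u_\rho$ on the same geometric component as $\red_q(\rho h_s)$, equals $(\red_q(\rho g h_s))_\rho$ for some $g\in\Gal(K^{\mathrm{ab}}/K)$.
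\end{thm}

Let $\mathcal A$ be the union over $M$ prime to $q$ of the spaces of $\F_p$-valued functions on the supersingular points of $X(M)_{\overline\F_q}$. For $\ell\neq q$ the group $\GL_2(\Q_\ell)$ acts on it by right translation. Let $\mathcal A_0$ consist of the functions that are constant on each geometric component, and put $\mathcal B=\mathcal A/\mathcal A_0$. If $w\in\mathcal B$ is fixed by $\GL_2(\Z_\ell)$ and $x=g\Z_\ell^2$ is a lattice, write $w_x=gw$.

\begin{lem}\label{lem:tree}
Let $\ell\neq q$, and let $w\in\mathcal B$ be nonzero and fixed by $\GL_2(\Z_\ell)$.
\begin{enumerate}
\item If $x$ is a sublattice or superlattice of $\Z_\ell^2$ of index $\ell$, then $w_x\notin\F_pw$.
\item If $\ell\neq p$ and $c$ is a nonconstant $\F_p$-valued function on the set $\mathbf P^1(\F_\ell)$ of sublattices of index $\ell$, then $\sum_xc(x)w_x\notin\F_pw$.
\end{enumerate}
\end{lem}

\begin{proof}
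By strong approximation for the quaternion algebra ramified at $q$ and $\infty$, the space $\mathcal A_0$ is the space of $\SL_2(\Q_\ell)$-invariants of $\mathcal A$. Since $\SL_2(\Q_\ell)$ is perfect, it follows that $\mathcal B$ has no nonzero $\SL_2(\Q_\ell)$-invariants. The stabilizers of two adjacent lattices generate a group containing $\SL_2(\Q_\ell)$. Therefore $w_x$ is not fixed by $\GL_2(\Z_\ell)$, which proves (1).

The functions $c$ with $\sum c(x)w_x\in\F_pw$ form a $\GL_2(\F_\ell)$-module. Suppose that it contains a nonconstant $c$. Choose the point $\infty$ so that $c$ is nonconstant on its complement $\F_\ell$. Subtracting a translate of $c$, we find in the module a nonzero function supported on $\F_\ell$ with sum zero. As $\ell\neq p$, the functions of sum zero form an irreducible representation of the affine group of $\F_\ell$. Hence $w_x-w_y=\varepsilon w$ for some $x\neq y$ and $\varepsilon\in\F_p$. By double transitivity this holds for all $x\neq y$ with the same $\varepsilon$. Three distinct points give $\varepsilon=2\varepsilon$. So $\varepsilon=0$ and $w_x$ is fixed by $\GL_2(\Z_\ell)$, a contradiction.
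\end{proof}

\begin{thm}\label{thm:indiv}
Let $q\nmid m$ be a Kolyvagin prime and $\lambda:E[p]\to\F_p$ a nonzero linear form. Then $(\lambda\otimes1)\bar z_\chi(\Fr_q^2)$ is a nonzero element of $\Omega$.
\end{thm}

\begin{proof}
By \eqref{eq:zbar} it suffices to treat the class $\sum_{n\mid m_0}b_{m_0/n}\bar\kappa_n$. Evaluating Kummer classes at $\Fr_q^2$ identifies $\widetilde E(\F_{q^2})/p$ with $E[p]$, so we may view $\lambda$ as a form on $\widetilde E(\F_{q^2})$.

Let $\Delta=\ker(\cG_1\to\Gamma)$, the torsion subgroup of
\[
\cG_1=\widehat K^\times\big/K^\times\widehat\Q^\times\textstyle\prod_{\ell\neq p}\cO_{K,\ell}^\times.
\]
An element of $K$ whose image in $K\otimes\Q_p$ lies in $\Q_p$ is rational. So the $p$-rational elements have image $\bigoplus_{\ell\neq p}K_\ell^\times/\Q_\ell^\times\cO_{K,\ell}^\times$ in $\cG_1$. The torsion subgroup $\Delta_1$ of this image is an $\F_2$-vector space, with basis the Artin symbols $\rho_r$ of uniformizers at the primes $r\mid D$, $r\neq p$. Let $\mathfrak R$ be a set of lifts of representatives of $\Delta/\Delta_1$; it satisfies the hypothesis of Theorem~\ref{thm:cv}. Lift the $b_\ell$ to $\Z$, and put
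\[
\Pi_s=\prod_r(1+\rho_r)\sum_{n\mid m_0}b_{m_0/n}D_ny_{n,s}.
\]
For large $s$, the numbers
\begin{equation}\label{eq:coeff}
\sum_{\rho\in\mathfrak R}\lambda(\red_q(\rho g\Pi_s)),\qquad g\in\Gal(K^{\mathrm{ab}}/K),
\end{equation}
are the coefficients of the image of our element of $\Omega$ in the group ring of $\Gal(K[p^s]/K)/\Delta$. We show that they are not all equal.

On the supersingular points of $X_1(N)$, the map $\Fr_q^2$ acts as a diamond operator. So $\pi$ maps them into one coset of $\widetilde E(\F_{q^2})$. Subtracting a constant and applying $\lambda$, we obtain $\phi\in\mathcal A$. A component $Y$ of $X(N)$ is totally ramified over a cusp of $X_1(N)$, and $\pi$ is optimal. Hence $\mathrm{Jac}(Y)\to\widetilde E$ is surjective on $p$-adic Tate modules. This map is defined over $\F_{q^2}$ for the structure in Theorem~\ref{thm:ihara}, because the diamond operators act trivially on the quotient $E$ of $J_1(N)$. So it is surjective on the $p$-parts of the groups of $\F_{q^2}$-points. By Theorem~\ref{thm:ihara}, the image of $\phi$ in $\mathcal B$ is nonzero. It satisfies $T_\ell\phi=a_\ell\phi$ in $\mathcal B$ for $\ell\nmid Nq$.

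Fix a basis $(1,\omega)$ of $\cO_K$, and use it to embed $K$ in $\mathrm M_2(\Q)$. Let $d_\ell=\mathrm{diag}(1,\ell)\in\GL_2(\Q_\ell)$. We may lift $x_{p^s}$ to a point $h_s=h_0d_p^s$ of the tower of modular curves, where $h_0$ has trivial components away from $N$. Then $x_{np^s}$ is the image of $h_s\prod_{\ell\mid n}d_\ell$. By Shimura's reciprocity law, $\sigma_\ell$ acts through the matrix $k_\ell$ of a unit of $\cO_{K,\ell}$, and $\rho_r$ through a matrix $g_r\in\GL_2(\Q_r)$ which moves $\Z_r^2$ to an adjacent lattice. Right translations commute with the Galois action and with reduction. Therefore
\[
\lambda(\red_q(g\Pi_s))=\alpha^{-s}(\Theta\phi)(\red_q(gh_s))+c_s,
\]
where $c_s$ does not depend on $g$, and
\[
\Theta=(1-\alpha^{-1}d_p^{-1})\prod_r(1+g_r)\prod_{\ell\mid m_0}\Bigl(b_\ell+\sum_{i=0}^\ell i\,k_\ell^id_\ell\Bigr).
\]
The lattices $k_\ell^id_\ell\Z_\ell^2$ run once through $\mathbf P^1(\F_\ell)$. Applying Lemma~\ref{lem:tree} to one factor at a time, we find that $\Theta\phi\neq0$ in $\mathcal B$.

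For $\ell\mid m_0$, the class of $\Theta\phi$ is fixed by $\cO_{K,\ell}^\times$, since $(\sigma_\ell-1)D_\ell=\ell+1-N_\ell$ and $p$ divides $\ell+1$ and $a_\ell$. At every other prime $\ell\neq q$ it is fixed by $\GL_2(\Z_\ell)$, an Iwahori subgroup, or a subgroup of type $\Gamma_1$. All these groups have determinant $\Z_\ell^\times$, so together they permute the geometric components transitively. Thus $\Theta\phi$ is nonconstant on the supersingular points of \emph{every} component. By Theorem~\ref{thm:cv}, for large $s$ we can vary $g$ so as to change one term of \eqref{eq:coeff} while keeping the others fixed.
\end{proof}

\begin{thm}\label{thm:mu}
For $\chi=1$, the pair $(C_1\otimes\Omega,\bar z_1)$ is of rank one.
\end{thm}

\begin{proof}
Put $\oV=\oT\otimes k$ and $\mathcal S=\rH^1(C_1\otimes k)$. By (G2) and Lemma~\ref{lem:local}(1), $\mathcal S$ is the space of classes in $\rH^1(G_\Sigma,\oV)$ that are ordinary at $p$, and $\rH^0(C_1\otimes k)=0$. We have $\bar z_1\neq0$ by Theorem~\ref{thm:indiv}. In view of \eqref{eq:dual}, it remains to show that $\dim_k\mathcal S=1$.

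The involution $\iota$ of $k$ is nontrivial, also for $p=2$, and $\tau$ acts semilinearly on $\mathcal S$. By Galois descent, $\mathcal S$ is spanned by $\tau$-invariant classes, and by \eqref{eq:tau} the line $k\bar z_1$ has an invariant generator $z$. Let $\oG$ be the absolute Galois group of $K_\infty(E[p])$. The group $\Gamma'$ of (G2) is central in $G_K/\oG$ and acts on $\oV$ by nontrivial scalars. So the restriction map $\rH^1(K,\oV)\to\Hom(\oG,\oV)$ is injective.

\emph{Step 1: reciprocity.} Let $\ell$ be a Kolyvagin prime, $g=\Fr_\ell$, and $s\in\mathcal S$. The local pairings of $\bar\kappa_\ell$ with $s$ vanish away from $\ell$, hence also at $\ell$. By \eqref{eq:fs} this says that $e((g\otimes1)z(g^2),(1\otimes\iota)s(g^2))=0$. Replace $s$ by its conjugate under $g$, whose value at $g^2$ is a nonzero multiple of $(g\otimes\iota)s(g^2)$. We obtain
\begin{equation}\label{eq:quad}
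e(z(g^2),s(g^2))=0\qquad\text{for all }s\in\mathcal S.
\end{equation}
By the Chebotarev density theorem and continuity, \eqref{eq:quad} also holds for $g=\tau h$ with $h\in\oG$.

\emph{Step 2: $z(\oG)$ spans $\oV$.} Suppose that it spans only a line $kx$. This line is $G_K$-stable. Since $\Fr_q^2\in\oG$ for a Kolyvagin prime $q$, Theorem~\ref{thm:indiv} shows that the line is not defined over $\F_p$. As $\F_p$ is algebraically closed in $k$, an element of $\GL_2(\F_p)$ with such an eigenline is scalar. So $G_K$ acts on $\oV$ by a character $\eta$, and $z=x\otimes c$ with $c\in\rH^1(G_\Sigma,k(\eta))$. For $v\mid p$ the line $T^+\otimes k$ is defined over $\F_p$, so it does not contain $x$, and the ordinary condition forces $c$ to vanish at $v$. Then $x'\otimes c\in\mathcal S$ for every $x'\in E[p]\otimes k$. Now \eqref{eq:quad} gives $c(\Fr_q^2)^2=0$, which contradicts Theorem~\ref{thm:indiv}.

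\emph{Step 3: conclusion.} Let $s\in\mathcal S$ be $\tau$-invariant, and let $W_0\subset\oV\oplus\oV$ be the image of $\oG$ under $(z,s)$. It is a compact $G_\Q$-stable subgroup, hence an $\F_p[[\Gamma']]$-module. Let $W$ be its span over the fraction field $k'$ of $\F_p[[\Gamma']]$. For $g=\tau h$ we have $(z,s)(g^2)=(1+\tau)(z,s)(h)$. So by \eqref{eq:quad} the nondegenerate quadratic form $(x,y)\mapsto e(x,y)$ vanishes on $(1+\tau)W_0$. After scaling by $\iota$-invariant elements of $k'$, it vanishes on $(1+\tau)W$. This is an additive group, so the form vanishes on its $k$-span. By Galois descent for $k'$, that span contains $W$.

Thus $kW_0$ is totally singular, and has dimension at most two. By Step~2 it is the graph of an endomorphism $A$ of $\oV$. Since $e(x,Ax)=0$ for all $x$, this endomorphism is a scalar. Then $s-Az$ vanishes on $\oG$, and so $s=Az$.
\end{proof}

\section{Equivalent main conjectures}\label{sec:equiv}

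\begin{thm}\label{thm:twist}
For every $\chi$, the pair $(C_\chi\otimes\Omega,\bar z_\chi)$ is of rank one, and its defect does not depend on $\chi$.
\end{thm}

\begin{proof}
We use induction on the number of prime factors of $m$. If $m=1$, the pair is $(C_1\otimes\Omega,\bar z_1)$ by Lemmas~\ref{lem:local}(1) and~\ref{lem:z}, and Theorem~\ref{thm:mu} applies.

Let $\ell\mid m$. After enlarging $\cO$, we extend $\chi|_{G_\ell}$ to a character $\chi_\ell$ of $\Gal(K[\ell p]/K)$ of $p$-power order. Put $\chi'=\chi\chi_\ell^{-1}$. The prime-to-$p$ part of its conductor is $m/\ell$. The complexes $C_\chi\otimes\Omega$ and $C_{\chi'}\otimes\Omega$ are Selmer complexes of the same module $\oT$, and they have the same local conditions away from $\ell$. This is clear at $p$. At the split places it follows from Lemma~\ref{lem:local}(1), since $\chi_\ell$ is unramified there and trivial modulo $\varpi$. At the inert places it holds because $\chi_\ell$ is locally trivial. There are now three cases.

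\emph{Suppose that $\ell=v\bar v$ splits.} The conditions at $v$ and $\bar v$ are zero for $\chi$ and unramified for $\chi'$. Since $\ell\equiv1\pmod p$, the determinant of $\Fr_v-1$ on $\oT$ is
\[
\gamma_v^{-2}-a_\ell\gamma_v^{-1}+1=-\gamma_v^{-1}\cE_\ell,
\]
and similarly at $\bar v$. By \eqref{eq:zbar} we have $\bar z_\chi=\cE_\ell\bar z_{\chi'}$. So (D2) and (D1) give
\[
\sL(C_{\chi'}\otimes\Omega,\bar z_{\chi'})=\cE_\ell^2\,\sL(C_\chi\otimes\Omega,\bar z_{\chi'})=\sL(C_\chi\otimes\Omega,\bar z_\chi).
\]

\emph{Suppose that $\ell$ is inert and $p\nmid a_\ell$.} The cohomology of $\oT$ at $\ell$ vanishes, so the two complexes agree, and $\bar z_\chi=a_\ell\bar z_{\chi'}$ with $a_\ell$ a unit.

\emph{Suppose that $\ell$ is a Kolyvagin prime.} By Lemma~\ref{lem:local}(3) we are in the situation of \S\ref{ss:switch}, with $C=C_{\chi'}\otimes\Omega$ and $C'=C_\chi\otimes\Omega$. Here $\cF$ consists of the unramified classes and $\cF'=\rH^1(U_\ell\otimes\Omega)$. Evaluation at $\Fr_\ell^2$ identifies $\cF$ with $\oT$, and evaluation at $\sigma_\ell$ identifies $\cF'$ with $\oT$. In \eqref{eq:zbar}, the terms with $\ell\nmid n$ are unramified at $\ell$. Applying \eqref{eq:fs} to the other terms gives
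\[
\bar z_\chi(\sigma_\ell)=(\Fr_\ell\otimes1)\,\bar z_{\chi'}(\Fr_\ell^2).
\]
This is nonzero by Theorem~\ref{thm:indiv} for $\chi'$ and $q=\ell$. Lemma~\ref{lem:switch} completes the induction.
\end{proof}

By (D3) we obtain the following.

\begin{cor}\label{cor:rank}
The pair $(C_\chi,z_\chi)$ is of rank one. Its defect is prime to $\varpi$, and the reduction of the defect modulo $\varpi$ does not depend on $\chi$.
\end{cor}

\section{Howard's divisibility at an arbitrary prime}\label{sec:div}

\begin{thm}\label{thm:div}
For every height one prime $\fP\neq(\varpi)$ of $\Lambda$ we have $\ord_\fP\sL(C_\chi,\kappa_\chi)\geq0$.
\end{thm}

Multiplying $\chi$ by a character of $\Gamma$ amounts to applying an automorphism of $\Lambda$. So we may assume that $\chi$ is trivial on a complement of the torsion subgroup of $\cG_m$, and that $\cO=\Z_p[\chi]$. Then $\Lambda$ is topologically generated by the values of $\Psi$.

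\subsection{Sequences of Kolyvagin primes}

Let $\Lambda_j$ be the quotient of $\Lambda$ by the $j$-th power of its maximal ideal, and put $\bT_j=\bT\otimes\Lambda_j$. Fix a nonprincipal ultrafilter on the positive integers; the words ``almost all $j$'' refer to it. Taking limits along the ultrafilter is a ring homomorphism $\prod_j\Lambda_j\to\Lambda$. Applied to matrix entries, it turns a sequence of complexes of free $\Lambda_j$-modules, of bounded ranks and in a fixed range of degrees, into a perfect complex over $\Lambda$. It does the same for chain maps and homotopies, so it preserves exact triangles. Modulo a fixed open ideal, the limit coincides with the $j$-th term for almost all $j$.

A \emph{Kolyvagin sequence} is a sequence $\bl=(\ell_j)$ of inert primes $\ell_j\nmid Npm$ such that $p^{j+1}$ divides $\ell_j+1$ and $a_{\ell_j}$. Let $\bn$ be a finite set of Kolyvagin sequences whose $j$-th terms are distinct for each $j$, and let $n_j$ be the product of these terms. Let $C_j(\bn)$ be the Selmer complex of $\bT_j$ with the conditions $U_v\otimes\Lambda_j$ on $\Sigma$ and the transverse condition at the primes dividing $n_j$. It differs from $C_\chi\otimes\Lambda_j$ by $\#\bn$ changes of the form \eqref{eq:switch}. So its minimal model, which lies in degrees $0$ to $3$, has ranks bounded independently of $j$. Let $C(\bn)$ be the limit. It inherits a cup product and an $\iota$-semilinear action of $\tau$, and $C(\emptyset)=C_\chi$.

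Choose $\nu$ such that $p^\nu$ kills the $p$-power torsion of $\rH^2(K_v,\bT)$ for all $v\mid Nm$. By Lemma~\ref{lem:koly} and \eqref{eq:triangle}, the only obstructions to $\kappa_{\chi,n_j}$ satisfying the local conditions modulo $p^j$ lie in the groups $\rH^2(K_v,\bT)[p^j]$. Hence $p^\nu\kappa_{\chi,n_j}$ lifts to $\rH^1(C_j(\bn))$. Let $\kappa(\bn)\in\rH^1(C(\bn))$ be the limit of a choice of lifts, with $\kappa(\emptyset)=p^\nu\kappa_\chi$.

When a sequence $\bl$ is added to $\bn$, the triangles \eqref{eq:switch} and the identities \eqref{eq:adj} and \eqref{eq:fs} for these classes pass to the limit. So Lemma~\ref{lem:switch} gives the following.

\begin{lem}\label{lem:step}
If $(C(\bn),\kappa(\bn))$ is of rank one and $\loc_{\bl}\kappa(\bn)\neq0$, then $(C(\bn\bl),\kappa(\bn\bl))$ is of rank one and has the same defect.
\end{lem}

\subsection{Choice of the primes}

Let $L$ be the residue field of $\Lambda_\fP$, a finite extension of $\Q_p$. Let $\psi:G_K\to L^\times$ be the reduction of $\Psi$, and put $V=T\otimes L$ and $\mathcal S(\bn)=\rH^1(C(\bn)\otimes L)$.

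If $E$ has complex multiplication by a field $K'$, then the primes ramified in $K'$ divide $N$. So $K'\neq K$, and $KK'/K$ is ramified at a place where $\psi$ is unramified. Together with Serre's theorem in the other case, this shows that $V(\psi)$ is absolutely irreducible, and that $V(\psi)\simeq V(\psi^{-1})$ only if $\psi^2=1$. If $\psi^2=1$, then $\iota$ preserves $\fP$ and acts trivially on $L$. In that case $\tau$ acts linearly on $V$ and $\mathcal S(\bn)$, with eigenspaces $V_\pm$ and $\mathcal S(\bn)_\pm$.

Let $G'\subset G_K$ be the intersection of $\ker\Psi$ with the kernel of the action on $T$. Let $\mathbf G$ be the group of all sequences $\bh=(h_j)$ in $G'$. Evaluation of cochains at $h_j$ is a chain map $C_j(\bn)\to\bT_j[-1]$. In the limit we obtain $c(\bh)\in\bT\otimes R$ for every $\Lambda$-algebra $R$ and $c\in\rH^1(C(\bn)\otimes R)$. If $R=\Lambda/\fP$, then $c$ modulo $p^i$ defines for almost all $j$ a class $c_j\in\rH^1(K,\bT/(\fP,p^i))$, and $c(\bh)\equiv c_j(h_j)$ for almost all $j$. Hence $c$ is a $G_K$-equivariant homomorphism on $\mathbf G$.

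\begin{lem}\label{lem:span}
For $\bh\in\mathbf G$ define $\mathrm{ev}_\bh:\mathcal S(\bn)\to V$ by $\mathrm{ev}_\bh(c)=c(\tau\bh\tau^{-1})+c(\bh)$. The maps $\mathrm{ev}_\bh$ span $\Hom(\mathcal S(\bn),V)$ if $\psi^2\neq1$, and they span $\bigoplus_\pm\Hom(\mathcal S(\bn)_\pm,V_\pm)$ if $\psi^2=1$.
\end{lem}

\begin{proof}
We first show that $\mathcal S(\bn)\to\Hom(\mathbf G,V)$ is injective. Let $c\in\rH^1(C(\bn)\otimes\Lambda/\fP)$ vanish on $\mathbf G$, and fix $i$. Then $c_j$ vanishes on $G'$ for almost all $j$, since otherwise we could choose $h_j$ with $c_j(h_j)\neq0$. The element of (G1) is central in $G_K/G'$, so $u-1$ kills $c_j$. By \eqref{eq:triangle}, the kernel of
\[
\rH^1(C_j(\bn)\otimes\Lambda/(\fP,p^i))\longrightarrow\rH^1(K,\bT/(\fP,p^i))
\]
is a quotient of
\[
\bigoplus_{v\mid p}\rH^0(K_v,\bT^-/(\fP,p^i))\oplus\bigoplus_{v\mid Nm}\rH^2(K_v,\bT)[(\fP,p^i)].
\]
By (G3) and the choice of $\nu$, this group is killed by a power of $p$ independent of $i$ and $j$. Passing to the inverse limit over $i$, we see that $c$ is torsion, as required.

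By absolute irreducibility, the maps $c\mapsto c(\bh)$ therefore span $\Hom(\mathcal S(\bn),V)$, and so do the maps $c\mapsto c(\tau\bh\tau^{-1})$. These two families are equivariant for the representations $V(\psi)$ and $V(\psi^{-1})$, respectively. If $\psi^2\neq1$ the representations are not isomorphic, so the pairs span the direct sum of the two spaces, and the first claim follows. If $\psi^2=1$, then $\mathrm{ev}_\bh(c)=(1\pm\tau)c(\bh)$ on $\mathcal S(\bn)_\pm$, which gives the second.
\end{proof}

Given $\bh$, the Chebotarev density theorem provides new primes $\ell_j$ whose Frobenius is $\tau h_j$ on any prescribed finite Galois extension of $\Q$. We take one that contains $K(E[p^{j+1}])$, splits $\bT_j$, and defines the finitely many global cochains coming from a basis of the minimal model of $C_j(\bn)$. Then $\bl=(\ell_j)$ is a Kolyvagin sequence and $\loc_{\bl}=\mathrm{ev}_\bh$.

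\begin{proof}[Proof of Theorem~\ref{thm:div}]
Call $\bn$ \emph{good} if $(C(\bn),\kappa(\bn))$ is of rank one with defect $p^{2\nu}\sL(C_\chi,\kappa_\chi)$. The empty set is good by Corollary~\ref{cor:rank}. Suppose that $\bn$ is good and $\dim\mathcal S(\bn)=1$. Then $\rH^2(C(\bn))_\fP$ is torsion-free and $\rH^0(C(\bn))=0$. All the remaining terms of \eqref{eq:defect} are nonnegative, and the theorem follows. It therefore suffices to show that if $\bn$ is good and $\dim\mathcal S(\bn)\geq2$, then some good set has smaller dimension.

The class $\kappa(\bn)$ is not torsion, so it is nonzero in $\rH^1(C(\bn)\otimes L')$ for the residue field $L'$ of all but finitely many height one primes. Lemma~\ref{lem:span} at such a prime shows that the homomorphism $\bh\mapsto\mathrm{ev}_\bh(\kappa(\bn))\in\bT$ is nonzero, say at $\bh_1$. In characteristic zero a subgroup of a vector space is Zariski dense in its span. So we can also find $\bh_2$ for which $\mathrm{ev}_{\bh_2}$ has, on $\mathcal S(\bn)$, the largest rank occurring in the space described by Lemma~\ref{lem:span}. For $\bh=\bh_1^a\bh_2^b$, each of the two conditions holds outside the zero set of a nonzero polynomial in $(a,b)$. Choose $\bh$ satisfying both, and let $\bl$ be a corresponding sequence. By Lemma~\ref{lem:step}, the set $\bn\bl$ is good.

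Put $\mathcal S=\mathcal S(\bn)$ and $\mathcal S'=\mathcal S(\bn\bl)$. By \eqref{eq:switch}, the kernel of $\mathrm{ev}_\bh$ on $\mathcal S$ equals the kernel of $c'\mapsto c'(\sigma_{\bl})$ on $\mathcal S'$. For $c\in\mathcal S$, the conjugate $\tau c$ is a Selmer class of the dual representation $V(\psi^{-1})$. Global reciprocity modulo each power of $p$ gives
\begin{equation}\label{eq:orth}
e\bigl(c'(\sigma_{\bl}),\tau\,\mathrm{ev}_\bh(c)\bigr)=0\qquad(c\in\mathcal S,\ c'\in\mathcal S').
\end{equation}

Suppose first that $\psi^2\neq1$, or that $\psi^2=1$ and both $\mathcal S_\pm$ are nonzero. Then $\mathrm{ev}_\bh$ is surjective. By \eqref{eq:orth} we get $\mathcal S'=\ker(\mathrm{ev}_\bh)$, and the dimension drops by two.

Otherwise $\psi^2=1$ and $\mathcal S=\mathcal S_\varepsilon$ for a sign $\varepsilon$, and $\mathrm{ev}_\bh$ has image $V_\varepsilon$. By \eqref{eq:orth}, $c'(\sigma_{\bl})\in V_\varepsilon$ for all $c'\in\mathcal S'$. Frobenius acts on tame inertia by $\ell_j\equiv-1$, so $c'(\sigma_{\bl})\in V_\mp$ for $c'\in\mathcal S'_\pm$. Hence $\mathcal S'_\varepsilon=\ker(\mathrm{ev}_\bh)$ has dimension $\dim\mathcal S-1\geq1$, while $\mathcal S'_{-\varepsilon}$ embeds in the line $V_\varepsilon$. Either the dimension has dropped, or it is unchanged and the previous case applies to $\bn\bl$.
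\end{proof}

\section{Special value formulas}\label{sec:values}

\begin{thm}\label{thm:value}
Let $d$ and $\chi$ be as in Theorem~\ref{thm:allp}(3), take $\cO=\Z_p$, and suppose that $\ord_{s=1}L(E^d/K,s)=1$. Then $\sL(C_\chi,z_\chi)$ is prime to the augmentation ideal, and its value at the trivial character is generated by
\[
c_\pi^2\cdot\Sha_{\mathrm{an}}(E^d/K)/\#\Sha(E^d/K).
\]
\end{thm}

\begin{proof}
Write $A=E^d$, whose Tate module over $K$ is $T(\chi)$, and write $\sim$ for equality up to a $p$-adic unit. By Gross--Zagier and Kolyvagin, $A(K)$ has rank one and $\Sha(A/K)$ is finite. The character $\chi$ has conductor $m=|d|$. Put $u_m=\#(\Z+m\cO_K)^\times/2$ and
\[
y=\sum_{g\in\Gal(K[m]/K)}\chi(g)\,g\pi(x_m)\in A(K)\otimes\Q.
\]
The Gross--Zagier formula \cite{GZ}, in the form of \cite[Thm.~1.1]{CST}, reads
\[
L'(A/K,1)=\frac{\int_{E(\mathbf C)}|\omega_E\wedge\overline\omega_E|}{|d|\sqrt{|D|}}\cdot\frac{\hat h_K(y)}{c_\pi^2u_m^2}.
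\]
(It applies to $\pi$ because a multiple of $\pi$ factors through $X_0(N)$.) The first fraction is the period of $A/K$ in the Birch--Swinnerton-Dyer formula. Write $y=rP$ with $P$ a generator of $A(K)$ modulo torsion, and put $I=|r|\cdot\#A(K)_\tors$. With $c_v$ the Tamagawa numbers of $A/K$, we get
\begin{equation}\label{eq:gz}
\Sha_{\mathrm{an}}(A/K)=\frac{I^2}{c_\pi^2u_m^2\prod_vc_v}.
\end{equation}

Next we specialize $\kappa_\chi$. Let $\varepsilon=1,-1,0$ according as $p$ is split, inert or ramified. We have $[K[mp]:K[m]]=(p-\varepsilon)/u_m$. Modulo torsion, the trace of $\pi(x_{mp})$ to $K[m]$ is $u_m^{-1}(a_p-\sum\Fr_v)\pi(x_m)$, summed over the places $v\mid p$ of residue degree $f_v=1$. Substituting $a_p=\alpha+p\alpha^{-1}$, we find in all three cases that $\kappa_\chi$ specializes in $A(K)\otimes\Q_p$ to
\begin{equation}\label{eq:spec}
u_m^{-1}\prod_{v\mid p}\bigl(1-\chi(\Fr_v)\alpha^{-f_v}\bigr)\cdot y\ \sim\ u_m^{-1}\prod_{v\mid p}n_v\cdot y,
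\end{equation}
where $n_v$ is the number of points of the reduction of $A$ at $v$.

Let $C_f$ be the Selmer complex of $T(\chi)$ with the Kummer conditions $(A(K_v)\widehat\otimes\Z_p)[-1]$. By Poitou--Tate duality its cohomology groups in degrees $1,2,3$ are $A(K)\otimes\Z_p$, $\mathrm{Sel}_{p^\infty}(A/K)^\vee$ and $A(K)[p^\infty]^\vee$, and the cup product is perfect modulo torsion. So $(C_f,y)$ is of rank one, and $\sL(C_f,y)\sim I^2/\#\Sha(A/K)$.

Let $C^\circ$ be obtained from $C_\chi\otimes\Z_p$ by truncating the local conditions at $p$ to degrees $\leq1$. It maps both to $C_\chi\otimes\Z_p$ and to $C_f$. The cone of the first map is $\bigoplus_{v\mid p}\rH^2(K_v,T^+(\chi))[-2]$, and the term at $v$ has order $\sim n_v$ by local duality. The cone of the second is a sum of finite local terms in degree one. At $v\mid p$ the term has order $\sim n_v$, because $\rH^1(K_v,T^+(\chi))$ is the group of points of the formal group. At a split $v\nmid p$ it is the quotient of $\rH^1(K_v,T(\chi))$ by the unramified classes, of order $\sim c_v$. At an inert $v\nmid p$ it is zero. By (D2),
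\[
\sL(C_\chi\otimes\Z_p,y)\sim\frac{I^2}{\#\Sha(A/K)\prod_{v\mid p}n_v^2\prod_{v\text{ split}}c_v}.
\]
At an inert $v\mid d$ the reduction is additive, so $c_v\sim\#\rH^1(K_v,T(\chi))$. By Lemma~\ref{lem:local}, $\prod_{v\text{ inert}}c_v\sim t_\chi^2$. Combining this with \eqref{eq:spec}, (D1) and \eqref{eq:gz} gives
\[
\sL(C_\chi\otimes\Z_p,z_\chi)\sim\frac{I^2}{u_m^2\,\#\Sha(A/K)\prod_vc_v}=c_\pi^2\,\frac{\Sha_{\mathrm{an}}(A/K)}{\#\Sha(A/K)}.
\]
The theorem follows from (D3).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first remove the assumption of optimality. For $\chi=1$ and odd $p$, the following invariance goes back to \cite{PR}.

\begin{lem}\label{lem:isog}
Let $\theta:E_1\to E$ be an isogeny over $\Q$, with $\theta^*\omega_E=c_\theta\,\omega_{E_1}$. If $(C_\chi(E_1),z)$ is of rank one, then so is $(C_\chi(E),\theta z)$, and $\sL(C_\chi(E),\theta z)=c_\theta^2\,\sL(C_\chi(E_1),z)$.
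\end{lem}

\begin{proof}
The map $C_\chi(E_1)\to C_\chi(E)$ is an isomorphism after inverting $p$, so only the prime $(\varpi)$ matters. Let $l^\pm$ be the length of the cokernel of $\theta$ on $T^\pm\otimes\cO$. Then $\ord_\varpi\deg\theta=l^++l^-$. Since the formal groups have height one, $\ord_\varpi c_\theta=l^+$. We compute $\sum_i(-1)^{i+1}\length\rH^i$ at $(\varpi)$ for the cone, using \eqref{eq:triangle} and the Euler characteristic formulas. The global term contributes $l^++l^-$, and the terms at $p$ contribute $-2l^-$. The other local terms contribute nothing, because by Lemma~\ref{lem:local} they have the same length for the two curves. Finally, $\theta$ multiplies the cup product by $\deg\theta$, which contributes $l^++l^-$. The total is $2l^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allp}]
Let $\pi_1:X_1(N)\to E_1$ be an optimal parametrization in the isogeny class of $E$. Its Manin constant is prime to $p$, because $p^2\nmid N$ \cite{Ces}. Let $z$ be the class $z_\chi$ for $\pi_1$, and put $\sL_\chi=\sL(C_\chi(E_1),z)$. By Corollary~\ref{cor:rank} and Theorem~\ref{thm:div}, the ideal $\sL_\chi$ is generated by a distinguished polynomial whose degree does not depend on $\chi$. By Lemma~\ref{lem:isog} and \eqref{eq:coh}, the modules $S_\chi$ and $X_\chi$ for $E$ have rank one. We saw in Section~\ref{sec:sel} that $S_\chi$ is torsion-free.

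Choose a cyclic isogeny $\theta_0:E_1\to E$. It is nonzero on $E_1[p]$, so by Theorem~\ref{thm:indiv} the class $\theta_0z$ generates $(S_\chi)_{(\varpi)}$. Then \eqref{eq:char} and Lemma~\ref{lem:isog} give
\[
-\ord_\varpi\ch(X_{\chi,\tors})=2\ord_\varpi c_{\theta_0}\geq0.
\]
Hence $X_{\chi,\tors}$ has trivial $\mu$-invariant.

Away from $(\varpi)$ we use Nekov\'a\v r's argument for dihedral extensions \cite[\S\S10.2--10.5]{Nek}. The duality \eqref{eq:dual} induces the generalized Cassels--Tate pairing $(\ ,\ )$ on $\rH^2(C_\chi)_\tors$. This pairing is skew-Hermitian, is nondegenerate at height one primes, and satisfies $(\tau x,\tau y)=(x,y)^\iota$. So $(x,\tau y)$ is a nondegenerate skew-symmetric $\Lambda_\fP$-bilinear form on $(X_{\chi,\tors})_\fP$. For $\fP\neq(\varpi)$ it is alternating, since $2$ is a unit in $\Lambda_\fP$. Therefore $X_\chi\sim\Lambda\oplus M_\chi\oplus M_\chi$ with $\mu(M_\chi)=0$. The semilinear action of $\tau$ gives $\ch(M_\chi)=\ch(M_\chi)^\iota$. This proves (1).

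Up to a translation by a rational torsion point, which does not affect $\kappa_\chi$, we have $\pi=\theta\circ\pi_1$ for an isogeny $\theta$. By \eqref{eq:tau}, \eqref{eq:char} and Lemma~\ref{lem:isog},
\[
\ch(S_\chi/\Lambda\kappa_\chi)^2=c_\pi^2t_\chi^2\,\sL_\chi\cdot\ch(M_\chi)^2.
\]
Thus $\sL_\chi=(P_\chi^2)$ for a distinguished polynomial $P_\chi$, and (2) follows. Part (3) is Theorem~\ref{thm:value} together with Lemma~\ref{lem:isog}.
\end{proof}

The remaining inputs are the following.

\begin{thm}[Smith {\cite[Thm.~1.1]{Smi}}]\label{thm:smith}
For every elliptic curve $A/\Q$, the nonzero integers $d$ for which $\mathrm{Sel}_{2^\infty}(A^d/\Q)$ has corank at most one have natural density one.
\end{thm}

\begin{thm}[OpenAI {\cite[Thm.~1.1]{OAI1}}]\label{thm:oai}
Let $A/\Q$ be an elliptic curve such that $\mathrm{Sel}_{2^\infty}(A/\Q)$ has corank $r\leq1$. Then $A$ has algebraic and analytic rank $r$, the group $\Sha(A/\Q)$ is finite, and $\Sha_{\mathrm{an}}(A/\Q)/\#\Sha(A/\Q)$ is a rational number which is a $2$-adic unit.
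\end{thm}

We also use that $\Sha_{\mathrm{an}}/\#\Sha$ is invariant under isogenies and under restriction of scalars \cite{Mil}. Thus for $A/\Q$, its value for $A/K$ is the product of its values for $A/\Q$ and $A^D/\Q$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The square-free integers $d\equiv1\pmod4$ prime to $ND$ have positive density. By Theorem~\ref{thm:smith} for $E$ and $E^D$, there is such a $d$ for which both $E^d$ and $E^{dD}$ have $2^\infty$-Selmer corank at most one. By Theorem~\ref{thm:oai}, both have analytic rank at most one. The product of their root numbers is the value at $-N$ of the quadratic character of $K$, which is $-1$ by Assumption~\ref{assu:heeg}. Hence $\ord_{s=1}L(E^d/K,s)=1$. By Theorem~\ref{thm:oai} again, $\Sha_{\mathrm{an}}(E^d/K)/\#\Sha(E^d/K)$ is a $2$-adic unit.

Let $\chi_d$ be the character of $K(\sqrt d)/K$. Theorem~\ref{thm:allp}(3) shows that the distinguished polynomial $P_{\chi_d}$ has a unit as its constant term, so it has degree zero. By Theorem~\ref{thm:allp}(2), $P_\chi=1$ for every $\chi$. With Theorem~\ref{thm:allp}(1), this is Conjecture~\ref{conj}.
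\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
By Theorem~\ref{thm:allp} it suffices to show that $P_1=1$. In case (1), the curves $E$ and $E^D$ have $p^\infty$-Selmer corank at most one by Gross--Zagier and Kolyvagin. The main theorem of \cite{OAI2} is the full Birch--Swinnerton-Dyer formula for every elliptic curve over $\Q$ with this property, so Theorem~\ref{thm:allp}(3) gives $P_1=1$. In case (2), \cite[Thm.~1.2.2(a)]{BCS} states that $\ch(X_{1,\tors})=\ch(S_1/\Lambda\kappa_1)^2$ in $\Lambda[1/p]$. Thus the distinguished polynomial $P_1$ is a unit in $\Lambda[1/p]$, and so it equals $1$.
\end{proof}

\end{document}
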